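\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Morphisms of large degree onto singular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\Q{\text{\bf Q}}
\def\cX{\mathcal{X}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cU{\mathcal{U}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

Few projective varieties have a non-invertible surjective endomorphism. Nakayama determined the normal complex surfaces that do, leaving open the klt del Pezzo surfaces of Picard number 1 \cite{Nakayama}; see also \cite{MY}. Joshi and Totaro settled the case of canonical singularities: if such a del Pezzo surface has an endomorphism of degree greater than 1, then it is a toric surface modulo a finite group acting freely in codimension 1 \cite{Joshi, Totaro}. Their proof runs through the list of canonical del Pezzo surfaces. It relies on Bott vanishing \cite{KT} for most of them, and on a Chern number inequality in the style of Amerik--Rovinsky--Van de Ven \cite{ARV} for the last one.

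Totaro's argument also bounds the degree of morphisms onto that last surface from any fixed smooth surface of Picard number 1. For smooth varieties, such bounds are the subject of a conjecture of Amerik \cite{Amerik, ARV, HM, SZ}. They are stronger than the absence of endomorphisms, and they cannot be proved by iterating a map.

We prove a bound of this kind for every normal surface outside an explicit list, and we show that the list is exact. Nothing is assumed about the singularities or the Picard number, and the source is allowed to vary. Call a normal projective surface {\it standard} if it has the form $S/G$, where $G$ is a finite group acting freely in codimension 1 and $S$ is a toric surface, an abelian surface, a $\P^1$-bundle over an elliptic curve, or a cone over an elliptic curve (the contraction of a negative section of such a bundle).

\begin{theorem}
\label{main}
Let $X$ be a normal complex projective surface with an ample divisor $H$. The following are equivalent.
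\begin{enumerate}
\item[(1)] $X$ is not standard.
\item[(2)] There is a constant $c$, depending only on $X$ and $H$, such that
$$\deg(f)\leq c\,(A\cdot f^*H)$$
for every smooth projective surface $Y$, every very ample divisor $A$ on $Y$ with $T_Y(A)$ globally generated, and every surjective morphism $f\colon Y\to X$.
\end{enumerate}
\end{theorem}

The left side of the inequality is quadratic in $f^*H$ and the right side is linear. That leads to the following extension of the theorem of Joshi and Totaro, which includes all the surfaces left open by Nakayama. An endomorphism $f$ is {\it int-amplified} if $f^*H-H$ is ample for some ample $H$. In Picard number 1, this means that $\deg(f)>1$.

\begin{theorem}
\label{delpezzo}
\begin{enumerate}
\item[(1)] Let $X$ and $Y$ be normal complex projective surfaces, with $X$ not standard and $Y$ of Picard number 1. Then the surjective morphisms $Y\to X$ have bounded degree.
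\item[(2)] For a klt del Pezzo surface $X$ of any Picard number, the following are equivalent: $X$ has an int-amplified endomorphism; $X$ is standard; $X$ is a toric surface modulo a finite group acting freely in codimension 1.
\end{enumerate}
\end{theorem}

No classification of del Pezzo surfaces enters the proof. Given a sequence of morphisms violating every inequality as in Theorem \ref{main}, let $D$ be the union of the curves in $X$ over which they become totally ramified. The pair $(X,D)$ is log canonical. For endomorphisms, such statements go back to Wahl and Broustet--H\"oring \cite{Wahl, BH}, and Calabi--Yau boundaries built from endomorphisms appear in \cite{Yoshikawa}. The main step is to show that the log tangent bundle of a dlt model of $(X,D)$ is nef. This sharpens, on surfaces, the pseudo-effectivity of the tangent sheaf proved for int-amplified endomorphisms by Matsumura and Zhong \cite{MZ}. It rests on a lower bound for the normal bundle of an arbitrarily singular curve (Lemma \ref{key}), which takes over the role of Nakayama's observation that negative curves are totally invariant \cite{Nakayama02}.

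It remains to classify dlt surface pairs with nef log tangent bundle (Theorem \ref{nef}). The smooth case without boundary is due to Campana and Peternell \cite{CP}; see \cite{Druel} for log smooth pairs. In Picard number 1 we use minimal orbifold rational curves, an idea that Li and Zhou applied to orbifolds with ample tangent bundle \cite{LZ}. In the presence of a boundary, we extend vector fields from the boundary.

The arguments are special to dimension 2, and we prove nothing in higher dimensions. The constant $c$ is not made explicit in general. For the $E_8$ surface studied by Totaro, with $H=-K_X$, we can take $c=4$ (Example \ref{e8}).

\section{Notation}

We work over $\C$. Surfaces are normal and projective, and curves on them are irreducible. Pullbacks and intersection numbers of Weil divisors are taken in Mumford's sense. A finite surjection is {\it quasi-\'etale} if it is \'etale in codimension 1. We write $a(E;X,D)$ for the log discrepancy of a prime divisor $E$ over a pair $(X,D)$, and $a_Y(F)$ for $a(F;Y,0)$.

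In a dlt pair $(X,D)$, the divisor $D$ is always reduced, possibly zero. Then $X$ has quotient singularities. The singular points of $D$ are nodes where two components meet, at smooth points of $X$. At any other point of $D$, the pair is analytically $(\C^2,\{y=0\})/\mu_r$ \cite[section 4.1]{KM}. Let $\cX$ be the smooth Deligne--Mumford stack with coarse space $X$ and with stabilizers only at the singular points. Put
$$V=T_{\cX}(-\log D),\qquad L=c_1(V)=-(K_X+D).$$
If we blow up a node and add the exceptional curve to $D$, or pass to a quasi-\'etale cover, the pair stays dlt and $V$ is replaced by its pullback.

For a curve $C\subset X$, let $\cC$ be the normalization of its inverse image in $\cX$. We say that $V$ is {\it nef} if no $V|_{\cC}$ has a quotient line bundle of negative degree. Since Harder--Narasimhan filtrations commute with finite covers, this is equivalent to nefness of $O(1)$ on $\P(V)$. If $C\not\subset D$, let $N_C$ be the quotient line bundle of $V|_{\cC}$ whose kernel is generically the tangent line of $C$. If $C\subset D$, there is an exact sequence
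\begin{equation}
\label{residue}
0\to O_{\cC}\to V|_{\cC}\to T_{\cC}(-\text{nodes})\to 0,
\end{equation}
where $O_{\cC}$ is spanned by $y\,\partial/\partial y$ for a local equation $y$ of $C$. In that case $V|_{\cC}$ is nef exactly when the number
\begin{equation}
\label{adjunction}
L\cdot C=2-2g(C)-\#\{\text{nodes on }C\}-\sum_{z\in C}(1-1/r_z)
\end{equation}
is nonnegative. Here $r_z$ is the order of the stabilizer at $z$.

\section{Total ramification}
\label{total}

Fix a surface $X$ and an ample divisor $H$. By a {\it cover} of $X$ we mean a triple $(Y,A,f)$ as in Theorem \ref{main}. Put $d=\deg(f)$ and $\varepsilon(f)=(A\cdot f^*H)/d$.

Let $E$ be a prime divisor over $X$. Each prime divisor $F$ over $Y$ that lies above $E$ has a ramification index $e_F$ and a residue degree $d_F$, and $\sum e_Fd_F=d$. Define
$$\alpha_f(E)=\frac{1}{d}\sum_F d_F\,a_Y(F)>0.$$
When $E$ is a curve on $X$, each $F$ is a curve on $Y$. Then $\alpha_f(E)=\sum d_F/d\leq 1$, with equality unless $f$ is ramified over $E$.

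The linear system $|2A-K_Y|$ is basepoint-free, as $T_Y(A)$ is globally generated. Choose general members $\Gamma\in|A|$ and $\Lambda\in|2A-K_Y|$. We may and will assume that they contain none of a given finite set of points and curves.

\begin{lemma}
\label{formula}
Let $X'\to X$ be a birational morphism of surfaces, and let $g\colon Z\to X'$ be the normalization of $X'$ in $\C(Y)$. Let $\Gamma_Z$ and $\Lambda_Z$ be the strict transforms of $\Gamma$ and $\Lambda$. Then $K_{X'}+B_{X'}\sim_{\Q}0$, where
$$B_{X'}=\sum_{E\subset X'}(1-\alpha_f(E))E+\frac{1}{d}\,g_*\Lambda_Z-\frac{2}{d}\,g_*\Gamma_Z.$$
\end{lemma}

\begin{proof}
A rational 2-form with divisor $2\Gamma-\Lambda$ on $Y$ has divisor $2\Gamma_Z-\Lambda_Z+\sum(a_Y(F)-1)F$ on $Z$. This is linearly equivalent to $g^*K_{X'}+\sum(e_F-1)F$. Apply $g_*$ and divide by $d$.
\end{proof}

Now suppose given a sequence of covers with $\varepsilon(f)\to 0$. We omit the index of the sequence. Say that $E$ is {\it totally ramified} if $\alpha_f(E)\to 0$.

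A sequence of effective $\Q$-divisors $M$ on a fixed surface is {\it negligible} if their degrees with respect to an ample divisor $H$ tend to zero. For any fixed Weil divisor $P$, the divisors $kH\pm P$ are nef for $k$ large, and so $M\cdot P\to 0$. It follows that the pullback of $M$ to any fixed birational model is negligible. For example, $f_*\Gamma/d$ has degree $\varepsilon(f)$, and hence its strict transform $g_*\Gamma_Z/d$ is negligible.

A {\it dlt model} of a log canonical pair $(X,D)$ is a dlt pair $(X',D')$ with a birational morphism to $X$, such that $K_{X'}+D'$ is the pullback of $K_X+D$ and $D'$ contains all the exceptional curves. Such models exist.

\begin{lemma}
\label{lc}
Only finitely many curves on $X$ are totally ramified. If $D$ is their sum, then $(X,D)$ is log canonical. On any dlt model $(X',D')$, each component $C$ of $D'$ is totally ramified and satisfies $(K_{X'}+D')\cdot C\leq 0$.
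\end{lemma}

\begin{proof}
At first let $D$ be any finite sum of distinct totally ramified curves. Then $B_X\geq D-M$, where
$$M=\sum_{C\subset D}\alpha_f(C)C+\frac{2}{d}f_*\Gamma$$
is negligible. By Lemma \ref{formula}, $(K_X+D)\cdot H\leq 0$. So the number of such curves is bounded, and we can let $D$ be the sum of all of them.

Let $E$ be an exceptional curve on a resolution $X'\to X$. Since $K_{X'}+B_{X'}$ is numerically trivial, it is the pullback of $K_X+B_X$. Comparing coefficients of $E$ and using $B_X\geq D-M$, we get
$$0<\alpha_f(E)\leq a(E;X,D)+o(1).$$
Thus $(X,D)$ is numerically log canonical, hence log canonical \cite[section 4.1]{KM}. Also, every $E$ with log discrepancy zero is totally ramified.

On a dlt model, $-(K_{X'}+D')\equiv B_{X'}-D'$. The right side is an effective divisor with no component in $D'$, minus a negligible divisor. Intersecting with $C$ and passing to the limit gives the last assertion.
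\end{proof}

\section{Normal bundle inequalities}

We use the reciprocity law for tame symbols. If $u$ and $\psi$ are nonzero meromorphic functions on a normal surface germ, then
\begin{equation}
\label{reciprocity}
\sum_R\ord\Bigl(\bigl(\psi^{v_R(u)}u^{-v_R(\psi)}\bigr)\big|_R\Bigr)=0.
\end{equation}
The sum is over the irreducible curve germs $R$, the number $v_R$ is the order of vanishing along $R$, and $\ord$ is the order on the normalization of $R$. This is the commutativity of intersection with two Cartier divisors \cite[Theorem 2.4]{Fulton}, \cite[Chow homology, ``A key lemma'']{Stacks}.

\begin{lemma}
\label{key}
Let $(X,D)$ be a dlt pair, and let $C\not\subset D$ be a curve containing no node of $D$. Let $g\colon Z\to X$ be a finite surjection of surfaces, of degree $d$. Write $g^*C=\sum e_jR_j$, and let $d_j$ be the degree of $R_j\to C$.

Let $\theta$ be a rational vector field on $Z$, regular at the generic point of each $R_j$. Let $W$ be an effective divisor containing no $R_j$, which bounds the poles of $dg(\theta)$ as a rational section of $g^*V$ in codimension 1.
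\begin{enumerate}
\item[(1)] If $\theta$ is tangent to none of the $R_j$, then $(\sum d_j)\deg N_C\geq -C\cdot g_*W$.
\item[(2)] If $Q$ is a quotient line bundle of $V|_{\cC}$ in which $dg(\theta)|_{R_j}$ has nonzero image for every $j$, then $d\deg Q\geq -C\cdot g_*W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $t$ be an equation of $C$ at its generic point. Then $\theta(t)/t$ has a simple pole along $R_j$, and its polar part does not change when $t$ is multiplied by a unit. So the formula
$$\langle s_j,dt\rangle=\bigl(t\,(\theta(t)/t)^{e_j}\bigr)\big|_{R_j}$$
defines a nonzero rational section $s_j$ of the pullback of $N_C$ to $R_j$, independent of $t$. Each branch of $R_j$ lifts to $\cC$ after a finite cover. The order of $s_j$ on the branch is defined as its order on that cover, divided by the degree of the cover. These orders add up to $d_j\deg N_C$. So it suffices to show, for each $z\in C$, that the orders of the $s_j$ on all the branches over $z$ add up to at least $-(C\cdot g_*W)_z$.

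Let $q\colon U\to U/G$ be a smooth analytic chart of $\cX$ at $z$, and let $\widehat Z$ be the normalization of $Z\times_XU$. Passing to $\widehat Z\to U$ multiplies both sides of the desired inequality by $|G|$. We prove the inequality separately over each branch $\beta$ of $q^{-1}(C)$.

Choose coordinates $(x,y)$ on $U$ so that the normalization of $\beta$ is $s\mapsto(\varphi(s),s^n)$. If $z\notin D$, arrange that $\ord\varphi\geq n$. If $z\in D$, arrange that $q^{-1}(D)=\{y=0\}$. Let $U'\to U$ be the map $(x,s)\mapsto(x,s^n)$, and put $u=x-\varphi(s)$. In the first case $d\varphi/dy$ is holomorphic in $s$, and in the second case $y\,d\varphi/dy$ is. In both cases, therefore,
$$du=dx-\frac{d\varphi}{dy}\,dy$$
is a nowhere vanishing holomorphic section of the pullback of $V^*$ to $U'$. Along $\{u=0\}$, it is a frame of $N_C^*$.

Let $Z'$ be the normalization of $\widehat Z\times_UU'$, a finite union of normal germs, and let $W'$ be the pullback of $W$. The curve $\{u=0\}$ maps birationally to $\beta$, and $U'\to U$ is \'etale at its general point. So the components of $\dv(u)$ on $Z'$ correspond bijectively and birationally to the branches in $\widehat Z$ over $\beta$, and their multiplicities are the corresponding $e_j$.

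The derivation $\theta$ extends to meromorphic functions on $Z'$, and $\dv\theta(u)\geq -W'$. Apply \eqref{reciprocity} to $u$ and $\psi=\theta(u)/u$. A component of $\dv(u)$ contributes the order of $\langle s_j,du\rangle$, which is the order of $s_j$. Any other curve $R$ contributes $-v_R(\psi)\ord(u|_R)$, and $-v_R(\psi)$ is at most the coefficient of $R$ in $W'$. So the sum of the orders of the $s_j$ over $\beta$ is at least
$$-\dv(u)\cdot W'=-\beta\cdot q^*g_*W,$$
where the equality is the projection formula. Summing over $\beta$ proves (1).

(2) Now let $s_j$ be the image of $dg(\theta)|_{R_j}$ in $Q$. In the same local setting, extend a frame of $Q^*$ along $\{u=0\}$ to a holomorphic section $\lambda$ of the pullback of $V^*$ to $U'$. Put $\psi=\langle dg(\theta),\lambda\rangle$. Then $\dv\psi\geq -W'$, and $\psi$ has order zero along each component of $\dv(u)$. Such a component contributes $e_j$ times the order of $s_j$ to \eqref{reciprocity}. Summing as before gives $\sum e_jd_j\deg Q\geq -C\cdot g_*W$.
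\end{proof}

\begin{corollary}
\label{isnef}
Suppose that a surface $X$ has a sequence of covers with $\varepsilon(f)\to 0$. Let $(X',D')$ be a dlt model of the pair $(X,D)$ in Lemma \ref{lc}. Then the log tangent bundle $V$ of $(X',D')$ is nef.
\end{corollary}

\begin{proof}
By Lemma \ref{lc} and \eqref{residue}, $V$ is nef on the components of $D'$. Let $C$ be any other curve on $X'$. It comes from a curve on $X$ outside $D$, and so it is not totally ramified. After blowing up nodes finitely many times, we can assume that $C$ contains no node of $D'$. Suppose that $V|_{\cC}$ has a quotient line bundle $Q$ of negative degree.

For each cover, let $g\colon Z\to X'$ be as in Lemma \ref{formula}. Let $\theta$ be a general section of $T_Y(A)$ divided by an equation of $\Gamma$. We claim that the poles of $dg(\theta)$ are bounded by
$$W=\Gamma_Z+\sum_{F\subset g^{-1}(D')}a_Y(F)F.$$
A curve of $Z$ not over $D'$ is a curve on $Y$, and there the claim is clear. Let $F$ lie over $D'$, with local parameter $t$. At the generic point of $F$, the map from the pullback of $\Omega^1_Y$ to $\Omega^1_Z(\log F)$ has determinant of order $a_Y(F)$. So $t^{a_Y(F)}$ times any logarithmic 1-form is in its image. Since $\theta$ is regular at the center of $F$ on $Y$, the claim follows.

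The divisor
$$\frac{1}{d}\,g_*W=\frac{1}{d}\,g_*\Gamma_Z+\sum_{E\subset D'}\alpha_f(E)E$$
is negligible by Lemma \ref{lc}. The $R_j$ are curves on $Y$, and $\theta$ is tangent to none of them because $T_Y(A)$ is globally generated. If $Q=N_C$, then Lemma \ref{key}(1) gives $\alpha_f(C)\to 0$, a contradiction. Otherwise the tangent line of $C$ maps nontrivially to $Q$ at a general point. That line lies in the image of $dg$ at a general point of each $R_j$. So Lemma \ref{key}(2) applies to the general $\theta$ and gives $\deg Q\geq -o(1)$, again a contradiction.
\end{proof}

\begin{example}
\label{e8}
Let $X$ be the $E_8$ del Pezzo surface without vector fields, and let $H=-K_X$, so that $H^2=1$. The pencil $|H|$ has two nodal rational members $F_1$ and $F_2$ in the smooth locus \cite{Totaro}. With $D=0$, we have $\deg N_{F_i}=H\cdot F_i-2=-1$. For any cover, Lemma \ref{key}(1) with $W=\Gamma_Z$ gives $\alpha_f(F_i)\leq\varepsilon(f)$. Lemma \ref{formula} gives $1-\alpha_f(F_1)-\alpha_f(F_2)\leq 2\varepsilon(f)$. Therefore
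$$\deg(f)\leq 4\,(A\cdot f^*H).$$
\end{example}

\section{Recognizing toric surfaces}

Call a surface {\it simply connected in codimension 1} if it has no quasi-\'etale cover of degree greater than 1. If $X'\to X$ is a birational morphism, this property passes from $X$ to $X'$, and the property of being toric passes from $X'$ to $X$.

\begin{lemma}
\label{basic}
Let $(X,D)$ be a dlt pair with $V$ nef.
\begin{enumerate}
\item[(1)] $L$ is nef, and $0\leq c_2(V)\leq L^2$.
\item[(2)] Every curve $C\not\subset D$ has $C^2\geq 0$. If $C^2=0$, its inverse image in $\cX$ is smooth.
\item[(3)] If $C\subset D$ and $C^2\geq 0$, then $(X,D-C)$ has nef log tangent bundle.
\item[(4)] Let $C\subset D$ contain a node, with $C^2<0$ and $L\cdot C>0$. Contracting $C$ gives a dlt pair $(X_1,D_1)$ with $V_1$ nef and $c_2(V_1)<L_1^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Pull back to a smooth projective surface that is generically finite over $\cX$, and apply the Chern class inequalities for nef bundles \cite[Theorem 2.5]{DPS}.

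(2) Differentiating a local equation of $C$ gives a nonzero map $N_C\to O(C)|_{\cC}$. It vanishes over the singular points of the inverse image of $C$. Now use that $\deg N_C\geq 0$.

(3) The new bundle contains $V$, with equality outside $C$. On $C$, it is an extension of line bundles of degrees $C^2$ and $L\cdot C$.

(4) The contraction $p\colon X\to X_1$ is a step of the minimal model program for $K_X+D$. So $(X_1,D_1)$ is dlt, and $L=p^*L_1-bC$ with $b>0$. Hence $L_1$ is nef and $L_1^2>L^2$. Also, $c_2(V)$ is the orbifold Euler characteristic of $X-D$ \cite[Theorem 10.8]{Megyesi}. As $X-D\cong X_1-D_1$, we get $c_2(V_1)=c_2(V)<L_1^2$.

It remains to check nefness on curves outside $D_1$. By \eqref{adjunction}, $C$ has only one node. So $(X_1,D_1)$ is $(\C^2,\{y=0\})/\mu_r$ at $p(C)$, with a diagonal action, and $V_1^*$ has the frame
$$dx=\frac{x}{r}\,d\log(x^r),\qquad \frac{dy}{y}=\frac{1}{r}\,d\log(y^r).$$
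The functions $x$ and $y$ become holomorphic on a finite normal cover of a chart of $\cX$, branched only over $C$. There these two forms are sections of the pullback of $V^*$ in codimension 1, hence everywhere. So the generic isomorphism $V\to V_1$ is regular along a finite cover of any curve outside $D$, and $V_1$ is nef.
\end{proof}

\begin{lemma}
\label{fibration}
Let $X$ be simply connected in codimension 1, and let $X\to\P^1$ be a morphism with general fiber $\P^1$. Suppose that all fibers are irreducible, and remain so after any finite base change and normalization. Then $X$ is toric.
\end{lemma}

\begin{proof}
Given three points of $\P^1$ and three integers at least 2, there is a finite Galois cover of $\P^1$ branched exactly at those points with those indices. Three multiple fibers would thus yield a nontrivial quasi-\'etale cover of $X$. So we can assume that the multiple fibers lie over $\{0,\infty\}$.

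Pull back by $t\mapsto t^N$, with $N$ divisible by the multiplicities, and normalize. All fibers are now reduced and irreducible of arithmetic genus 0, so we get a Hirzebruch surface $S$ with $X=S/\mu_N$. A generator of $\mu_N$ preserves the ruling. It is therefore a semisimple element of $\Aut^0(S)$, and so it lies in a maximal torus. That torus has dimension 2, and hence $X$ is toric.
\end{proof}

\begin{lemma}
\label{node}
Let $(X,D)$ be a dlt pair with $X$ rational, and let $z$ be a node of $D$. If the evaluation map $H^0(\cX,V)\to V|_z$ has rank $k$, then a torus of dimension $k$ acts faithfully on $(X,D)$.
\end{lemma}

\begin{proof}
The linear algebraic group $\Aut^0(X,D)$ has Lie algebra $H^0(\cX,V)$. Its action on the tangent lines of the two branches at $z$ is a homomorphism to $(\C^*)^2$, whose derivative is the evaluation map. A maximal torus maps onto the image.
\end{proof}

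\begin{lemma}
\label{rankone}
Let $X$ be a klt del Pezzo surface of Picard number 1, simply connected in codimension 1. If $T_{\cX}$ is nef, then $X$ is toric.
\end{lemma}

\begin{proof}
A {\it teardrop} is a nonconstant representable morphism $\phi\colon\P(1,m)\to\cX$, for some $m\geq 1$. Teardrops exist, because the smooth locus of a klt del Pezzo surface contains complete rational curves, by Keel and McKernan \cite{KMcK}. Choose a teardrop of least degree with respect to an ample Cartier divisor on $X$.

Consider the stack of twisted stable maps of genus 0 to $\cX$, with one marked point (the stacky point) if $m>1$ and none if $m=1$. It is a proper Deligne--Mumford stack, quasi-finite over the corresponding stack for $X$ \cite[Theorem 1.4.1]{AV}. Let $\cK$ be the connected component containing our teardrop.

Every member of $\cK$ has irreducible domain. Indeed, a reducible tree has at least two end components, and one of them is unmarked. That one is a teardrop, and so it carries the whole degree. The other is then contracted and has at most two special points, contrary to stability. By Mori's bend-and-break, it follows that
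\begin{equation}
\label{bend}
\text{only finitely many members of $\cK$ contain two given points of $X$.}
\end{equation}

For each member, $\phi^*T_{\cX}$ is a sum of two line bundles \cite{MT}. Let their degrees be $a/m\geq b/m$. Then $b\geq 0$ by nefness, and $a>m$ because the tangent bundle of $\P(1,m)$ has degree $(m+1)/m$. So $H^1(\phi^*T_{\cX})=0$, and $\phi^*T_{\cX}$ is generated by global sections away from the marked point. By deformation theory \cite[section 4.5]{AGV}, $\cK$ is smooth, and the evaluation map $\text{ev}\colon\cU\to\cX$ from the universal curve is submersive away from the marked section.

Suppose that $m>1$. The marked section maps to one singular point of $X$, and
$$\dim\cK=h^0(\phi^*T_{\cX})-2=\lfloor a/m\rfloor+\lfloor b/m\rfloor\geq 1.$$
By \eqref{bend}, $\dim\cK=1$. So ev is \'etale outside the marked section, which it contracts. Let $U$ be the coarse space of $\cU$. The finite part of the Stein factorization of $U\to X$ is quasi-\'etale, and hence $U\to X$ is birational. The ruling of $U$ becomes a $\P^1$-bundle after a finite base change and normalization. By Lemma \ref{fibration}, $U$ is toric, and so $X$ is toric.

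Suppose now that $m=1$, and write $C$ for a general fiber of $\cU\to\cK$. Over the smooth locus $X^0$, the stack $\cU$ has trivial stabilizers. For if a nontrivial cyclic group of automorphisms of $\phi\colon\P^1\to\cX$ fixed a point over $X^0$, the quotient would give a teardrop of smaller degree. Thus ev is smooth and proper over $X^0$, and its fibers are connected because $X^0$ has no nontrivial finite \'etale cover. The fibers have dimension $-K_X\cdot C-2$, which is at most 1 by \eqref{bend}. If it were 0, then $X$ would be the coarse space of $\cU$, which is impossible in Picard number 1. So $-K_X\cdot C=3$, the stack $\cK$ has dimension 2, and $C$ maps into $X^0$.

Let $\Phi$ be a general fiber of ev. The surface $S'=\cU\times_{\cX}C$ is a smooth family of curves over $C\cong\P^1$. It has a tautological section $\sigma'$, and
$$\sigma'^2=-K_{\cU}\cdot C+K_X\cdot C=2-3=-1.$$
A smooth family of curves of positive genus over $\P^1$ with a section is a product, and its sections have square zero. So $\Phi\cong\P^1$.

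Hence $S=\cU\times_{\cK}\Phi$ is a Hirzebruch surface. It maps onto $X$ by \eqref{bend}, contracting the tautological section $\sigma$. Write $\sigma^2=-e$. The images of $S'$ and $S$ in $\cU$ are divisors pulled back from $\cX$ and $\cK$, respectively. Rescale their classes to $\eta$ and $\kappa$, so that
$$\eta\cdot C=\kappa\cdot\Phi=1,\qquad \eta\cdot\Phi=\kappa\cdot C=0.$$
On $S$, we have $\eta\equiv\sigma+eC$ and $\kappa\equiv C$, and so $\eta^2\kappa=e\,\eta\kappa^2>0$. On $S'$, we have $\kappa\equiv\sigma'+\Phi$ and $\eta\equiv\Phi$, and so $\eta\kappa^2=\eta^2\kappa$. Therefore $e=1$. Contracting $\sigma$ gives a finite morphism $\P^2\to X$ under which $-K_X$ pulls back to $O(3)$. It is quasi-\'etale, and so $X\cong\P^2$.
\end{proof}

\begin{lemma}
\label{chain}
Let $(X,D)$ be a dlt pair with $V$ nef, where $X$ is rational and simply connected in codimension 1. Suppose that $D$ is connected and reducible, with a component $C$ such that $L\cdot C>0$. Then $X$ is toric.
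\end{lemma}

\begin{proof}
By \eqref{adjunction}, $D$ is a chain of rational curves with $C$ at one end. The inner components lie in the smooth locus of $X$, and $C$ contains at most one singular point. The other end $E$ contains either at most one singular point, or exactly two, both with $r_z=2$.

Blow up the node on $C$, at least once, until $C^2<0$ and the strict transform of $C$ on the minimal resolution has square at most $-2$. It suffices to treat the new pair, which we again call $(X,D)$. Let $(X_1,D_1)$ be the contraction of $C$. Then $X$ and $X_1$ have the same minimal resolution, so every action of a torus on $X_1$ lifts to $X$. The divisor $D_1$ is still a reducible chain with $E$ at one end, and its other end contains one singular point.

Let $p\colon P=\P(V_1)\to\cX_1$ be the bundle of rank-1 quotients, with tautological class $\zeta$. By Lemma \ref{basic}(4), $\zeta$ is nef and $\zeta^3=L_1^2-c_2(V_1)>0$. We have $K_P=-2\zeta-p^*D_1$. The stack $P$ agrees with its klt coarse space in codimension 1. So Kawamata--Viehweg vanishing \cite[Theorem 2.70]{KM} gives
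$$H^1(\cX_1,V_1(-D_1))=H^1(P,K_P+3\zeta)=0.$$
Thus every section of $V_1|_{D_1}$ extends to $\cX_1$.

By \eqref{residue}, $V_1$ is trivial on the inner components of $D_1$. On an end with at most one singular point, choose a coordinate $s$ with a zero at the node and a pole at the singular point, if there is one. The vector field $s\,\partial/\partial s$ lifts to a section of $V_1$ on that component, since $H^1(O_{\cC})=0$. Together with $y\,\partial/\partial y$, it spans the fiber of $V_1$ at the node. It follows that every section of $V_1|_E$ extends along the chain, and hence to $\cX_1$. If $E$ contains at most one singular point, Lemma \ref{node} now gives a 2-dimensional torus, and $X$ is toric.

Suppose that $E$ contains two singular points $z$ and $z'$. The section $y\,\partial/\partial y$ on $E$ and Lemma \ref{node} give a faithful action of $\C^*$ on $(X,D)$. It fixes three points of $E$, hence all of $E$. We use the structure of surfaces with a $\C^*$-action \cite{OW}. The curve $E$ can be taken as the source of the action, and passing to the limit in $E$ defines a rational map $\tau\colon X\dashrightarrow E$. This becomes a morphism after a blow-up at the sink, when the sink is a point. Its fibers are chains of orbit closures running from $E$ to the sink.

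In a linearizing chart $\C^2/\pm1$ at $z$, the map $\tau$ is $(x,y)\mapsto x^2$. So the orbit closure $F_z$ that starts at $z$ has multiplicity 2 in $\tau^*(z)$. If $\tau^*(z)$ had another component, then $F_z$ would miss the sink and be a proper part of a fiber, so that $F_z^2<0$. Since $F_z\not\subset D$, that is excluded by Lemma \ref{basic}(2). Hence $\tau^*(z)=2F_z$, and likewise for $z'$. The double cover of $E$ branched at $z$ and $z'$ then pulls back to a quasi-\'etale double cover of $X$. This contradiction shows that the case does not occur.
\end{proof}

\begin{theorem}
\label{nef}
Let $(X,D)$ be a dlt surface pair with nef log tangent bundle. Then $X$ has a Galois quasi-\'etale cover which is a toric surface, an abelian surface, or a $\P^1$-bundle over an elliptic curve.
\end{theorem}

\begin{proof}
If $K_X$ is pseudo-effective, then Lemma \ref{basic}(1) gives $D=0$, $K_X\equiv 0$ and $c_2(T_{\cX})=0$. By Lu and Taji, a klt surface with these properties is a quotient of an abelian surface by a finite group acting freely in codimension 1 \cite{LT}.

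Assume that $K_X$ is not pseudo-effective. By Greb--Kebekus--Peternell, after passing to a Galois quasi-\'etale cover we can assume that every quasi-\'etale cover of $X$ is \'etale \cite[Theorem 1.5]{GKP}. The surface $X$ is birationally ruled.

Suppose that it is ruled over a curve $B$ of positive genus. The ruling is a morphism $X\to B$, as $X$ has rational singularities. A nonzero 1-form on $B$ pulls back to a section of $V^*$. This section vanishes nowhere, for otherwise $V$ would have a negative quotient on a general curve through a zero. So $B$ is elliptic and $\cX\to B$ is a submersion. The stabilizer at a singular point of $X$ fixes no nonzero covector, and so $X$ is smooth. Thus $X$ is a $\P^1$-bundle over $B$.

From now on $X$ is rational, hence simply connected in codimension 1. We show that it is toric. By Lemma \ref{basic}(2) and (3), we can assume that $D$ is exactly the union of the curves with negative square.

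Suppose that $L\equiv 0$. Then $V$ is semistable with vanishing Chern numbers. Such a sheaf on a klt variety is given on the smooth locus by a representation of the fundamental group \cite{LT}. That group is finitely generated with no nontrivial finite quotient, so the representation is trivial by Malcev's theorem. Thus $V$ is trivial. A nontrivial stabilizer would act nontrivially on the fiber of $V$, and so $X$ is smooth. If $D$ had no node, its components would be elliptic curves, and $c_2(V)$ would be the Euler characteristic of $X$, which is positive. So $D$ has a node, and $X$ is toric by Lemma \ref{node}.

Suppose that $L\not\equiv 0$. If the Picard number $\rho$ is 1, then $D=0$ and Lemma \ref{rankone} applies. Let $\rho\geq 2$. If the components of $D$ span the closed cone of curves, then $D$ is the support of an ample divisor, and Lemma \ref{chain} applies. Otherwise the cone has an extremal ray spanned by a nef class $\xi$ with $\xi^2=0$.

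We claim that some such ray has $K_X\cdot\xi<0$. If not, then each of them has $L\cdot\xi=D\cdot\xi=0$, because $-K_X=L+D$. By the Hodge index theorem, $\xi$ is proportional to $L$. So the cone is spanned by $\xi$ and the components of $D$. For $\rho=2$, these all lie on the line $\xi^{\perp}$, which is absurd. For $\rho\geq 3$, the cone is polyhedral and contains the positive cone of the intersection form. It therefore has only one supporting hyperplane at $\xi$, and $\xi$ is not extremal. The claim follows.

Contracting this ray gives a ruling $X\to\P^1$ with irreducible fibers. Let $mF$ be a fiber. Then $F^2=0$, so $F\not\subset D$, and the inverse image of $F$ in $\cX$ is smooth by Lemma \ref{basic}(2). The normalized base change of degree $m$ over a small disc is quasi-\'etale. Its central fiber is thus reduced, connected and locally irreducible, so it is $\P^1$. Any other local base change is dominated by a base change of this $\P^1$-bundle. By Lemma \ref{fibration}, $X$ is toric.
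\end{proof}

\section{Conclusions on morphisms and endomorphisms}

Statement (2) of Theorem \ref{main} fails exactly when $X$ has a sequence of covers with $\varepsilon(f)\to 0$. This property does not depend on $H$, and it passes from a surface to its image under any surjective morphism of surfaces.

\begin{lemma}
\label{iterate}
A surface $X$ with an int-amplified endomorphism $h$ has a sequence of covers with $\varepsilon(f)\to 0$.
\end{lemma}

\begin{proof}
Choose an ample $H$ and $q>1$ with $h^*H-qH$ nef. Put $H_n=(h^n)^*H$. Then $H_n-q^nH$ is nef, and so $H\cdot H_n\leq q^{-n}\deg(h^n)H^2$. Fix a resolution $\mu\colon Y\to X$ and a suitable $A$. For a constant $k$, we have $\mu_*A\cdot H_n\leq kH\cdot H_n$. Hence $\varepsilon(h^n\circ\mu)=O(q^{-n})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ has a sequence of covers with $\varepsilon(f)\to 0$. By Corollary \ref{isnef} and Theorem \ref{nef}, a birational model $X'\to X$ has a Galois quasi-\'etale cover $S'$ which is toric, abelian, or a $\P^1$-bundle over an elliptic curve. The normalization $S$ of $X$ in $\C(S')$ is Galois and quasi-\'etale over $X$, and it is a birational contraction of $S'$. So $X$ is standard.

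For the converse, it suffices to find such a sequence when $X$ is toric, abelian, or a $\P^1$-bundle over an elliptic curve $B$. Toric and abelian surfaces have int-amplified multiplication maps. By Atiyah's classification \cite{Atiyah}, after an \'etale cover a $\P^1$-bundle over $B$ is either $\P(O\oplus M)$ or $\P(F_2)$, where $F_2$ is the nonsplit extension of $O$ by $O$.

In the split case, a suitable choice of origin gives $[2]^*M\cong M^k$, with $k=2$ if $\deg M=0$ and $k=4$ otherwise. The fiberwise $k$th power map, followed by the projection from the pullback under $[2]$, is then an int-amplified endomorphism.

Finally let $X=\P(F_2)$, with section $\sigma$ of square zero and fiber $F$, and put $H=\sigma+F$. Since $[n]^*F_2\cong F_2$, there are \'etale endomorphisms $h_n$ of degree $n^2$ with $h_n^*H\equiv\sigma+n^2F$. Given $k\geq 1$, take a general section of $(F_2^*\otimes M)\boxtimes O(k)$ on $B\times\P^1$, where $M$ has large degree. Its zeros are simple and lie in distinct fibers over $B$. Blowing them up gives a conic bundle $Y\to B$ and a morphism $f\colon Y\to X$ over $B$ of degree $k$.

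For $b$ large, $A_0=-K_Y+bf^*F$ and $A_0-K_Y$ are very ample. Put $A=3A_0$. Then
$$T_Y(A)\cong\Omega^1_Y(2A_0)\otimes O(A_0-K_Y)$$
is globally generated, and $A\cdot f^*F=6$. As $n\to\infty$,
$$\varepsilon(h_n\circ f)=\frac{A\cdot f^*\sigma+6n^2}{kn^2}\longrightarrow\frac{6}{k}.$$
Since $k$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{delpezzo}]
(1) Fix an ample divisor $H_Y$ on $Y$, a resolution of $Y$, and a divisor $A$ on the resolution as in Theorem \ref{main}. If $f^*H\equiv qH_Y$, then $\deg(f)=q^2H_Y^2/H^2$, while $A\cdot f^*H$ is a fixed multiple of $q$. So Theorem \ref{main} bounds $q$.

(2) If $X$ has an int-amplified endomorphism, it is standard by Lemma \ref{iterate} and Theorem \ref{main}. If $X=S/G$ is standard, then $S$ is again a klt del Pezzo surface. So $S$ is rational, and hence toric.

It remains to construct an int-amplified endomorphism of $S/G$ when $S$ is toric. We generalize a familiar construction on $\P^1$ \cite{DM}. Let a finite group $G_0$ act linearly on a vector space $E$, and let $m\equiv 1\pmod{|G_0|}$ be large. Then a general equivariant map $E\to E$, homogeneous of degree $m$, vanishes only at the origin. Indeed, let the stabilizer of a line $\C v$ act on that line by a character $\psi$, and let $E^{\psi}$ be the corresponding eigenspace. By interpolation on the orbit and averaging, the value at $v$ of an equivariant map can be any vector of $E^{\psi}$. So vanishing at $v$ imposes $\dim E^{\psi}$ conditions. The lines with this stabilizer and character form a family of smaller dimension, and there are finitely many such families.

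Now write $S$ as the GIT quotient of the spectrum $\bigoplus_\chi E_\chi$ of its Cox ring by $T=\text{Hom}(\text{Cl}(S),\C^*)$, where the $E_\chi$ are the weight spaces \cite{Cox}. Semistability of a point depends only on which of its components are zero. The action of $G$ lifts to an extension $\widetilde G$ of $G$ by $T$. As $\widetilde G$ is reductive, we can choose homogeneous generators of the Cox ring on which it acts linearly, permuting the $E_\chi$. Take a finite subgroup $G_0\subset\widetilde G$ that maps onto $G$.

Apply the previous construction to one $E_\chi$ in each orbit, with its stabilizer in $G_0$ and a common $m>1$. We obtain a $G_0$-equivariant product of finite maps $E_\chi\to E_\chi$, homogeneous of degree $m$. It induces a $G$-equivariant endomorphism of $S$ which multiplies divisor classes by $m$. This descends to an int-amplified endomorphism of $X$.
\end{proof}

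\begin{remark}
In the theorem of Joshi and Totaro, $G$ also preserves the open torus orbit. That follows from Theorem \ref{delpezzo} whenever $X$ is canonical. In that case $|G|K_X^2=K_S^2\leq 9$, so $|G|\leq 9$ and $G$ is supersolvable. It lies in a maximal reductive subgroup of $\Aut(S)$, and hence it normalizes a maximal torus \cite[II.5.16]{SS}.

The extra conclusion is false for klt surfaces. The icosahedral group acts on $\P(1,1,2)$ freely in codimension 1. The quotient is a klt del Pezzo surface of Picard number 1, with an endomorphism of degree greater than 1 and a point of type $E_8$. On the other hand, a finite group acting on a toric surface and preserving the open orbit is solvable. So the quotient by such a group has solvable local fundamental groups, and it cannot have an $E_8$ point.
\end{remark}

\end{document}
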